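\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\vr}{\varrho}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vF}{\vc{F}}
\newcommand{\vQ}{\vc{Q}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bM}{\mathbb{M}}
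\newcommand{\bI}{\mathbb{I}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}

\title{On the sharp density and a characterization of ``wild'' initial data for the barotropic Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that wild data for the barotropic Euler system in dimension $d=2,3$ are dense in $W^{s,q}$ whenever $s<1+d/q$. For $q=2$ this threshold is optimal. If the pressure is $\vr^\gamma$, with any $\gamma>1$, the associated admissible entropy solutions are global in time and uniformly bounded. If $\gamma\le 1+2/d$, we also show that \emph{every} finite energy datum has a global weak solution satisfying the total energy inequality. It is unique exactly up to the first time at which some dissipative solution loses energy, and at that time it branches into a continuum of solutions satisfying the local energy balance.
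\end{abstract}

\section{Introduction}

Since the work of De Lellis and Sz\'ekelyhidi \cite{DS}, convex integration has produced many initial states from which an inviscid fluid can evolve in infinitely many admissible ways. Such states are called wild. They are dense in Lebesgue spaces, both for incompressible fluids (Sz\'ekelyhidi and Wiedemann \cite{SW}) and for compressible ones \cite{CVY,CF,BM}. Our goal is to find how strong a topology can be allowed in the compressible case and, for gases, to identify the data for which uniqueness fails.

\subsection{Barotropic Euler system}

The density $\vr$ and the momentum $\vm=\vr\vu$ of a barotropic fluid on the torus $\Td=\R^d/\mathbb{Z}^d$, $d=2,3$, obey
\begin{equation}\label{euler}
\partial_t\vr+\Div\vm=0,\qquad \partial_t\vm+\Div\Big(\frac{\vm\otimes\vm}{\vr}\Big)+\Grad p(\vr)=0 .
\end{equation}
We assume that $p\in C^\infty(I)$ and $p'>0$ on an open interval $I\subset(0,\infty)$. Let $P$ solve $\vr P'-P=p$. For $U=(\vr,\vm)$ we write
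\[
\cS(U)=\frac{\vm\otimes\vm}{\vr}+p(\vr)\bI,\qquad E(U)=\frac{|\vm|^2}{2\vr}+P(\vr),\qquad
\cF(U)=\Big(\frac{|\vm|^2}{2\vr^2}+P'(\vr)\Big)\vm,
\]
and $\cE(U)=\int_{\Td}E(U)\dd x$. In the \emph{isentropic case}, $p=\vr^\gamma$, $P=\vr^\gamma/(\gamma-1)$, $\gamma>1$, and $I=(0,\infty)$.

\begin{Definition}[\bf Admissible entropy solution]\label{D1}
Let $0<T\le\infty$. A function $U\in L^\infty((0,T)\times\Td)$, with $\vr$ ranging in a compact subset of $I$, is an \emph{admissible entropy solution} with data $U_0=(\vr_0,\vm_0)$ if
\begin{align}
\int_0^T\!\!\int_{\Td}[\vr\,\partial_t\varphi+\vm\cdot\Grad\varphi]\dd x\dd t&=-\int_{\Td}\vr_0\varphi(0)\dd x,\label{w1}\\
\int_0^T\!\!\int_{\Td}[\vm\cdot\partial_t\boldsymbol\varphi+\cS(U):\Grad\boldsymbol\varphi]\dd x\dd t&=-\int_{\Td}\vm_0\cdot\boldsymbol\varphi(0)\dd x,\label{w2}\\
\int_0^T\!\!\int_{\Td}[E(U)\partial_t\varphi+\cF(U)\cdot\Grad\varphi]\dd x\dd t&\ge-\int_{\Td}E(U_0)\varphi(0)\dd x\label{w3}
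\end{align}
for all $\varphi,\boldsymbol\varphi\in C^1_c([0,T)\times\Td)$, with $\varphi\ge0$ in \eqref{w3}.
\end{Definition}

\subsection{Wild data, main results}

\begin{Definition}[\bf Wild data]
The data $U_0$ are \emph{wild} if, for some $T>0$, they admit infinitely many admissible entropy solutions on $(0,T)$ that are pairwise distinct on every interval $(0,\tau)$. They are \emph{globally wild} if one can take $T=\infty$.
\end{Definition}

\begin{mdframed}
\begin{Theorem}[\bf Density of wild data]\label{T1}
Let $1\le q<\infty$ and $0\le s<1+\frac dq$. Let $(\vr_0,\vu_0)\in W^{s,q}(\Td)$, with $\vr_0$ ranging in a compact subset of $I$, and let $\ep>0$.
\begin{itemize}
\item[(i)] There exist wild data $(\vr_{0,\ep},\vr_{0,\ep}\vu_{0,\ep})$, continuous and smooth away from one point, with
\[
\|\vr_{0,\ep}-\vr_0\|_{W^{s,q}(\Td)}+\|\vu_{0,\ep}-\vu_0\|_{W^{s,q}(\Td)}<\ep .
\]
\item[(ii)] In the isentropic case, for any $\gamma>1$, these data are globally wild.
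\end{itemize}
In contrast, no data in $W^{s,2}(\Td)$ with $s>1+\frac d2$ and with density ranging in $I$ are wild.
\end{Theorem}
\end{mdframed}

By Sobolev embedding, smooth data are thus limits of wild data in $C^\alpha$ for every $\alpha<1$.

Our second result concerns the isentropic case and arbitrary data of \emph{finite energy}: $\vr_0\ge0$, $\vm_0=0$ where $\vr_0=0$, and $\cE_0=\cE(U_0)<\infty$. Quotients by $\vr$ are set to zero on the vacuum.

\begin{Definition}[\bf Dissipative solution]\label{D2}
A function $U\in C_{\rm weak}([0,\infty);L^\gamma\times L^{\frac{2\gamma}{\gamma+1}})$, with $\vr\ge0$, $\vm=0$ where $\vr=0$, and $U(0)=U_0$, is a \emph{dissipative solution} if there are weakly measurable families of measures on $\Td$, $\bM(t)$ symmetric matrix valued and $\fp(t)$ scalar, such that \eqref{w1}, \eqref{w2} hold with $\bM+\fp\bI$ in place of $\cS(U)$ and, for a.a.\ $t$,
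\begin{equation}\label{rel}
\bM\ge\frac{\vm\otimes\vm}{\vr},\qquad \fp\ge p(\vr),\qquad
\cE_{\rm rel}(t):=\int_{\Td}\Big(\frac12\tr\bM+\frac{\fp}{\gamma-1}\Big)\le\cE_0 .
\end{equation}
It is a \emph{finite energy weak solution} if the first two relations in \eqref{rel} are equalities.
\end{Definition}

By weak lower semicontinuity, $\cE(U(t))\le\cE_0$ for every $t$. We set
\[
T_*=\inf\big\{t\ge0\ \big|\ \cE(U(t))<\cE_0\ \mbox{for some dissipative solution } U \mbox{ with data } U_0\big\}\in[0,\infty].
\]

\begin{mdframed}
\begin{Theorem}[\bf Characterization of non-uniqueness]\label{T2}
Let $p=\vr^\gamma$, $1<\gamma\le1+\frac2d$. Any data $U_0$ of finite energy admit a finite energy weak solution on $(0,\infty)$. More precisely:
\begin{itemize}
\item[(i)] On $[0,T_*)$ all dissipative solutions coincide with one weak solution of constant energy.
\item[(ii)] If $T_*<\infty$, there is a continuum of finite energy weak solutions on $(0,\infty)$, pairwise distinct on every interval $(T_*,T_*+\tau)$. In $(T_*,\infty)\times\Td$ their density is smooth and positive, their momentum is locally bounded, and
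\[
\partial_tE(U)+\Div\cF(U)=0\quad\mbox{in the sense of distributions.}
\]
\item[(iii)] If $T_*=0$, these solutions attain the data strongly: $U(t)\to U_0$ and $E(U(t))\to E(U_0)$ in $L^1(\Td)$ as $t\to0$.
\end{itemize}
\end{Theorem}
\end{mdframed}

Thus, if entropy solutions are only required to be locally bounded for $t>0$ and to attain their data strongly, then \emph{the data are wild if and only if $T_*=0$}, and wild data are always globally wild. For example, $T_*=0$ whenever one entropy solution dissipates energy from the start, as it does in the presence of a shock.

Chiodaroli and Feireisl \cite{CF} proved the density of wild data in $L^q$, with solutions that are local in time. Chen, Vasseur, and Yu \cite{CVY} had obtained global solutions under the total energy inequality only. Recently, Boutros and Markfelder \cite{BM} proved density in $L^q$ with admissible entropy solutions on arbitrary finite time intervals, for $1<\gamma\le1+2/d$. Theorem \ref{T1} removes the restriction on $\gamma$ and raises the topology to the threshold of classical well-posedness. The smooth data of \cite{CKMS} are not wild, as they lose uniqueness only at a positive time. For incompressible fluids, data just below Lipschitz regularity with non-unique energy admissible solutions were found by Mengual \cite{Men} and by Cheskidov, Zeng, and Zhang \cite{CZZ}.

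Theorem \ref{T2} is a compressible counterpart of the recent theorem of Demmel and Wiedemann \cite{DW}, who solved the incompressible Euler system for all $L^2$ data under the total energy inequality. They also point out that non-uniqueness is equivalent to the existence of a subsolution with an energy deficit. Restarting a subsolution, taking convex combinations, and mollifying at a time dependent scale are the devices of their proof, and we use all three. The additional points here are the variable density, possibly with vacuum, the exact branching time, and the local energy balance.

Following Gebhard and Kolumb\'an \cite{GK} and Markfelder \cite{Mar}, we treat the energy flux as an unknown of the convex integration. As in \cite{BM}, subsolutions for large times are built from dissipative solutions. The wild data in Theorem \ref{T1} are nested sequences of the steady vortices of Gavrilov \cite{Gav}.

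\section{Convex integration ansatz}

\subsection{Smooth solutions}

We use the following classical facts, see Kato \cite{Kato} and Dafermos \cite[Chapter V]{Daf}.

\begin{Proposition}\label{P0}
Data in $W^{s,2}(\Td)$, $s>1+d/2$, with density ranging in $I$, admit a $C^1$ solution on some interval $[0,T]$. Any admissible entropy solution with the same data coincides with it as long as both exist. The solution has finite speed of propagation and is smooth if the data are smooth. In the latter case, if a smooth force that is small enough in $C([0,T];W^{k,2})$, $k$ large, is added to the momentum equation, a smooth solution still exists on $[0,T]$ and is $C^1$-close to the original one.
\end{Proposition}

This gives the last assertion of Theorem \ref{T1}.

\subsection{Subsolutions}

Put $H=P-\frac d2p$. For fields $(U,\bS,\vF)$, with $\bS$ symmetric, we always write
\[
\fR=\bS-\cS(U),\qquad \vQ=\vF-\cF(U),\qquad e=\tfrac12\tr\bS+H(\vr)=E(U)+\tfrac12\tr\fR .
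\]
We call $(U,\bS,\vF)$ a \emph{subsolution} if $\fR\ge0$ and, in the sense of distributions,
\begin{gather}
\partial_t\vr+\Div\vm=0,\qquad\partial_t\vm+\Div\bS=0,\label{s1}\\
\partial_te+\Div\vF\le0.\label{s2}
\end{gather}
It \emph{has data} $U_0$ if \eqref{w1}--\eqref{w3} hold with $\bS,e,\vF$ in place of $\cS(U),E(U),\cF(U)$. Adding a multiple of $\vr$ to $P$, and the same multiple of $\vm$ to $\vF$, changes neither these notions nor $\vQ$.

We keep the density fixed and look for perturbations $w=(w_1,w_2,w_3)$ of $(\vm,\bS,\vF)$ with values in $Z=\R^d\times\R^{d\times d}_{\rm sym}\times\R^d$ that solve
\begin{equation}\label{lin}
\Div w_1=0,\qquad\partial_tw_1+\Div w_2=0,\qquad\tfrac12\partial_t\tr w_2+\Div w_3=0 .
\end{equation}

\section{Application of convex integration}

The next result is a variant of those in \cite{Mar,BM}, and its proof follows the scheme of \cite{DS}. We give the details because we need a uniform bound in regions where $\fR$ degenerates.

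\begin{Proposition}\label{P1}
Let $(U,\bS,\vF)$ be continuous on an open set $\Omega\subset(0,\infty)\times\Td$, with $\vr\in I$ and $\fR>0$. Let $\Omega_j$ be a Whitney decomposition of $\Omega$ into disjoint open cubes. Then there are fields $\vm^\alpha\in L^\infty_{\rm loc}(\Omega)$, $\alpha\in[0,1]$, pairwise distinct on each $\Omega_j$, such that
\[
1_{\Omega_j}\big(\vm^\alpha-\vm,\ \cS(\vr,\vm^\alpha)-\bS,\ \cF(\vr,\vm^\alpha)-\vF\big)
\]
solves \eqref{lin} in $\mathcal D'(\R\times\Td)$ for every $j$ and $\alpha$. The $\vm^\alpha$ are bounded in $\Omega$ provided that
\begin{equation}\label{unif}
\vr\mbox{ ranges in a compact subset of }I,\qquad|\vm|+|\fR|\le C,\qquad|\fR|+|\vQ|\le C\lambda_{\min}[\fR].
\end{equation}
\end{Proposition}

\begin{proof}
\emph{Step 1: the convex hull.} Let
\[
z_\vr(\vv)=\vr\big(\vv,\ \vv\otimes\vv,\ (\tfrac12|\vv|^2+P'(\vr))\vv\big),\qquad K_{\vr,L}=\{z_\vr(\vv):|\vv|\le L\},
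\]
and let $\cU_{\vr,L}$ be the interior of the convex hull of $K_{\vr,L}$. The set $K_{\vr,L}$ is the image of a fixed set under an invertible linear map that is continuous in $\vr$. Hence $\{(\vr,z):z\in\cU_{\vr,L}\}$ is open. We claim that
\[
z:=(\vm,\bS-p(\vr)\bI,\vF)=z_\vr(\vu)+(0,\fR,\vQ)\in\cU_{\vr,L}\quad\mbox{for $L$ large.}
\]
An interior point of a convex hull is interior to the hull of finitely many of the generating points. So, if the claim fails, there is a nonzero linear form $l(w)=\vc a\cdot w_1+\mathbb B:w_2+\vc b\cdot w_3$ with $l(z_\vr(\vv))\ge l(z)$ for all $\vv\in\R^d$. The cubic term forces $\vc b=0$, and then $\mathbb B\ge0$. The choice $\vv=\vu$ gives $\mathbb B:\fR\le0$, so $\mathbb B=0$. Finally $\vc a=0$, a contradiction.

By openness, one $L$ serves for any compact set of $(\vr,\vu,\fR,\vQ)$ with $\fR>0$, in particular for each cube. Under \eqref{unif}, put $r=\min\{1,\lambda_{\min}[\fR]\}$. Then $(\vr,\vu,\fR/r,\vQ/r)$ ranges in such a compact set, and
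\[
z=(1-r)z_\vr(\vu)+r\big[z_\vr(\vu)+(0,\fR/r,\vQ/r)\big].
\]
So one $L$ serves for all of $\Omega$.

\emph{Step 2: localized waves.} Let $\Ov w$ be a multiple of $z_\vr(\vv)-z_\vr(\vv')$. Take a unit vector $\xi\perp\vv-\vv'$ and $\tau=-\vv\cdot\xi$. Then
\[
\Ov w_1\cdot\xi=0,\qquad\tau\Ov w_1+\Ov w_2\xi=0,\qquad\tfrac\tau2\tr\Ov w_2+\Ov w_3\cdot\xi=0.
\]
The matrix $\mathbb B=\Ov w_2+\tau(\xi\otimes\Ov w_1+\Ov w_1\otimes\xi)$ satisfies $\mathbb B\xi=0$ and $\tr\mathbb B=\tr\Ov w_2$. With $\Pi=|\eta|^2\bI-\eta\otimes\eta$, define a homogeneous polynomial $A(\sigma,\eta)$ of degree six by
\begin{gather*}
A_1=|\eta|^4\Pi\Ov w_1,\qquad
A_2=|\eta|^2\big[\Pi\mathbb B\Pi-\sigma(\eta\otimes\Pi\Ov w_1+\Pi\Ov w_1\otimes\eta)\big],\\
A_3=|\eta|^4\Pi\Ov w_3-\tfrac\sigma2\tr(\Pi\mathbb B\Pi)\,\eta .
\end{gather*}
Since $\Pi\eta=0$, we have $A_1\cdot\eta=0$, $\sigma A_1+A_2\eta=0$ and $\frac\sigma2\tr A_2+A_3\cdot\eta=0$. Also $A(\tau,\xi)=\Ov w$. Hence, for any cut-off function $\chi$,
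\begin{equation}\label{wave}
A(\partial_t,\Grad)\big[-n^{-6}\chi\cos(n(\tau t+\xi\cdot x))\big]=\chi\,\Ov w\cos(n(\tau t+\xi\cdot x))+O(1/n)
\end{equation}
is a compactly supported solution of \eqref{lin}.

\emph{Step 3: Baire category.} Fix $j$. Let $X_0$ be the set of solutions $w\in C_c^\infty(\Omega_j;Z)$ of \eqref{lin} with $z+w\in\cU_{\vr,L}$ everywhere. It is convex, bounded, and contains $0$. Its weak closure $X$ in $L^2$ is compact and metrizable. Put $J(w)=\int_{\Omega_j}{\rm dist}^2(z+w,K_{\vr,L})$.

Let $w\in X_0$ and $N=\dim Z$. At a given point write $z+w=\sum_{i=0}^N\lambda_iz_i$ as a convex combination of points of $K_{\vr,L}$, with $\lambda_0$ the largest weight. For a suitable $i$, the vector $\Ov w=\frac12\lambda_i(z_i-z_0)$ satisfies
\[
z+w\pm\Ov w\in\cU_{\vr,L},\qquad|\Ov w|\ge{\rm dist}(z+w,K_{\vr,L})/(2N)>0 .
\]
The distance is positive because $z_2'>z_1'\otimes z_1'/\vr$ for all $z'\in\cU_{\vr,L}$. By continuity, both properties persist in a small ball, with $4N$ in place of $2N$. Using Vitali's theorem, we add waves \eqref{wave} in finitely many disjoint such balls. This gives $w^n\in X_0$ with $w^n\rightharpoonup w$ and $\liminf\|w^n-w\|^2_{L^2}\ge cJ(w)$, where $c=c(N)>0$.

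The identity map from $X$ to $L^2$ with the norm topology is a pointwise limit of continuous maps, namely mollifications. So its points of continuity are residual in $X$. The preceding paragraph and a diagonal argument show that $J=0$ at each of them. As $X$ is convex and not a singleton, it has no isolated points, and a residual subset has the cardinality of the continuum. For such $w$ we have $z+w=z_\vr(\vm^\alpha/\vr)$ a.e., with $\vm^\alpha=\vm+w_1$ and $|\vm^\alpha|\le L\vr$. Distinct $w$ give distinct $\vm^\alpha$.
\end{proof}

Summing over the cubes, and noting that Whitney cubes near $t=0$ are small, we obtain:

\begin{Corollary}\label{C1}
Let $(U,\bS,\vF)$ be a bounded subsolution on $(0,T)$ with data $U_0$ and density ranging in a compact subset of $I$. Suppose that it is continuous and satisfies $\fR>0$ and \eqref{unif} on an open set $\Omega$ containing points with arbitrarily small $t$, and that $\fR=0$, $\vQ=0$ a.e.\ outside $\Omega$. Then $U_0$ is wild. It is globally wild if $T=\infty$.
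\end{Corollary}

\section{Construction of wild data}\label{S4}

We prove Theorem \ref{T1}(i). Fix $\beta\in(\frac12,1)$ with $\beta>s-d/q$. We will use the scaling bound
\begin{equation}\label{scal}
\|G(\cdot/h)\|_{W^{s,q}}\le Ch^{d/q-s}\quad\mbox{for small $h$ and $G$ in a bounded subset of }C_c^\infty(B_1).
\end{equation}
By mollification we may assume that $(\vr_0,\vu_0)$ is smooth. Cutting off its difference from its value at the origin, at scale $h$, changes it by $O(h^{1+d/q-s})$. So we may assume that it is constant near the origin and, after a Galilean transformation, equal to $(\vr_*,0)$ there. The smooth solution $\widetilde U$ from Proposition \ref{P0} then equals $(\vr_*,0)$ in $[0,T]\times B_r$ for some $T,r>0$. Everything in this section takes place in that cylinder. Outside it we keep $\widetilde U$, with $\fR=0$ and $\vQ=0$.

\subsection{Nested vortices}

There are $\vv_0,\pi_0\in C_c^\infty(\R^d)$, $\vv_0\ne0$, solving
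\begin{equation}\label{gav}
\Div\vv=0,\qquad\Div(\vv\otimes\vv+\pi\bI)=0,\qquad\vv\cdot\Grad\pi=0 .
\end{equation}
For $d=2$, take a circular flow supported in an annulus. For $d=3$, this is Gavrilov's theorem \cite{Gav}; see Fanelli and Feireisl \cite{FF} for its use in compressible models.

A compactly supported divergence free field has zero integral. Hence $d\int\pi_0=-\int|\vv_0|^2<0$, and we may assume $\pi_0(0)=\min\pi_0<0$. Take $\chi\in C_c^\infty(\pi_0(0),0)$ with $\int\chi^2=1$. Then $\vv=\chi(\pi_0)\vv_0$ and $\pi=-\int_{\pi_0}^\infty\chi^2\le0$ are again compactly supported and solve \eqref{gav}. After rescaling $x$, there are $\mu\in(0,1)$ and a vector $\vc b$ such that $(\vv,\pi)=(0,-1)$ in $B_\mu$, while the support of $(\vv,\pi)$ and its translate by $\vc b$ are disjoint subsets of $B_1$.

For $k\ge k_0$ set $h_k=\mu^k$, $a_k=h_k^\beta$, and
\[
\vv_k=a_k\big[\vv(x/h_k)-\vv(x/h_k-\vc b)\big],\qquad\pi_k=a_k^2\big[\pi(x/h_k)+\pi(x/h_k-\vc b)\big].
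\]
These fields solve \eqref{gav} and are supported in $B_{h_k}$. In $B_{h_{k+1}}$ we have $\vv_k=0$ and $\pi_k=-a_k^2$. For $k_0$ large, define $\Ov U=(\Ov\vr,\Ov\vm)$ by
\[
p(\Ov\vr)=p(\vr_*)+\sum_k\pi_k,\qquad\Ov\vm=\sum_k\vm_k,\qquad\vm_k=\sqrt{\Ov\vr}\,\vv_k .
\]
Then $\Div\vm_k=0$ and $\cS(\Ov U)=p(\vr_*)\bI+\sum\bS_k$, where $\bS_k=\vv_k\otimes\vv_k+\pi_k\bI$ is divergence free. Each $\cF(\Ov\vr,\vm_k)$ is divergence free by Bernoulli's law. So $\Ov U$ is a steady solution, smooth off the origin, with $\Div\cF(\Ov U)=0$. With $\vr_\circ=\Ov\vr(0)$,
\begin{equation}\label{st}
|\Ov\vr-\vr_\circ|+|x||\Grad\Ov\vr|\le C|x|^{2\beta},\qquad|\Ov\vm|\le C|x|^\beta .
\end{equation}
In particular, $\Ov\vr\in C^1$.

Both $\Ov\vm/\Ov\vr$ and $\Ov\vr-\vr_*$ are sums of terms $a_kG_k(x/h_k)$ with $G_k$ bounded in $C_c^\infty(B_1)$; for the density, telescope over the partial sums of $\sum\pi_k$. By \eqref{scal}, their $W^{s,q}$ norms are at most $C\sum_{k\ge k_0}h_k^{\beta+d/q-s}$. We fix $k_0$ so large that this is as small as required and $h_{k_0}<r$. \emph{The new data are $\Ov U$ in $B_r$ and $U_0$ elsewhere.}

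The two vortices of each pair lie in the same ambient pressure. Therefore $\vm_k(x)=\vc w_k(x)-\vc w_k(x-h_k\vc b)$, where $\vc w_k$ is the divergence free momentum of the first one. Put
\[
\vc W_k(x)=\int_0^1\vc w_k(x-\sigma h_k\vc b)\dd\sigma,\qquad\bA_k=h_k(\vc W_k\otimes\vc b+\vc b\otimes\vc W_k).
\]
Then $\bA_k$ is supported in $B_{h_k}$, and
\begin{equation}\label{Ak}
\Div\bA_k=\vm_k,\qquad|\bA_k|+h_k|\Grad\bA_k|\le Ca_kh_k,\qquad\int\tr\bA_k\dd x=\int\tr\bS_k\dd x=0 .
\end{equation}

\subsection{Subsolution}

We switch the vortices off one after another, from the smallest to the largest. The low pressure core of a dead vortex carries a positive stress $\fR$. A slight displacement of mass passes part of this stress to the next vortex.

We choose parameters $\ep_0$, $\delta\le1$, $\Lambda>2/\mu$ and $t_0$, in this order. The constants $c,C>0$ do not depend on $\delta$, $\Lambda$ or $t\in(0,t_0]$, while $c_\Lambda,C_\Lambda$ may depend on $\Lambda$. Let $h(t)>0$ solve $h'=\delta h^\beta$, $h(0)=0$, and write
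\[
a=h^\beta,\qquad\omega=h'/h=\delta a/h,\qquad y=x/h .
\]
We require $t_0<T$ and $\Lambda h(t_0)<h_{k_0}$.

Let $\phi$ be smooth, radial, radially non-increasing, positive exactly in $B_1$, and of integral one. Put $\phi_\lambda=\lambda^{-d}\phi(\cdot/\lambda)$ and
\[
f=\ep_0\big(\phi_{2/\mu}+\phi_\Lambda-2\phi_{\mu^2}\big),\qquad\theta=\phi(y/\Lambda).
\]
The norms $\|f\|_{L^\infty}$, $\|f\|_{L^1}$ and $\|y\cdot\nabla f\|_{L^1}$ are bounded independently of $\Lambda$. Since $\int f=0$, there is a smooth radial $\psi$ with $\Delta\psi=f$ that vanishes for $|y|\ge\Lambda$. Its radial derivative is $-|y|^{1-d}\int_{|y|}^\Lambda f(\sigma)\sigma^{d-1}\dd\sigma$. The monotonicity of $\phi$ gives
\begin{equation}\label{psi}
|\psi|+|\nabla\psi|+|\nabla^2\psi|\le C_\Lambda\theta,\qquad\int\psi\dd y=\frac1{2d}\int|y|^2f\dd y\ge c\,\ep_0\Lambda^2 .
\end{equation}
For $\Psi(t,x)=a^2h^2\psi(y)$ we get
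\begin{equation}\label{Psi}
\Delta_x\Psi=a^2f(y),\qquad\Grad\partial_t\Psi=a^3\psi_1(y),\qquad\partial_t^2\Psi=a^4\psi_2(y),\qquad|\psi_1|+|\psi_2|\le C_\Lambda\theta .
\end{equation}

Let $\chi_k(t)=\zeta(h(t)/h_k)$, where $\zeta$ is smooth and non-decreasing, $\zeta=0$ on $[0,\mu]$ and $\zeta=1$ on $[1,\infty)$. Define
\begin{gather*}
\vr=\Ov\vr-\Delta_x\Psi,\qquad\vm=\vm^\flat+\Grad\partial_t\Psi,\qquad\vm^\flat=\sum_k(1-\chi_k)\vm_k,\\
\bS=p(\vr_*)\bI+\sum_k(1-\chi_k)^2\bS_k+\sum_k\chi_k'\bA_k-\partial_t^2\Psi\,\bI .
\end{gather*}
Equations \eqref{s1} hold by \eqref{Ak}. The fields coincide with $(\Ov U,\cS(\Ov U))$ for $|y|\ge\Lambda$. With $c_k=1-(1-\chi_k)^2$,
\begin{equation}\label{Rey}
\fR=\Big[p(\Ov\vr)-p(\vr)-\sum_kc_k\pi_k\Big]\bI+\sum_k\chi_k'\bA_k+\Big[\frac{\vm^\flat\otimes\vm^\flat}{\Ov\vr}-\frac{\vm\otimes\vm}{\vr}-\partial_t^2\Psi\,\bI\Big].
\end{equation}

Suppose $h_{k+1}\le h(t)\le h_k$. Then $\chi_j=1$ for $j>k$ and $\chi_j=0$ for $j<k$. So $-\sum c_j\pi_j$ lies between $0$ and $Ca^2$, is supported in $|y|\le1/\mu$, and is at least $a_{k+1}^2\ge\mu^2a^2$ for $|y|\le\mu^2$. Moreover, $p(\Ov\vr)-p(\vr)=p'(\tilde\vr)a^2f$ for an intermediate value $\tilde\vr$. We fix $\ep_0$ so small that the first of these terms absorbs the contribution of $-2\ep_0\phi_{\mu^2}$ to the second. The first bracket in \eqref{Rey} is then at least $c\,a^2(\phi_{2/\mu}+\phi_\Lambda)(y)$.

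The middle term in \eqref{Rey} is supported in $|y|\le1/\mu$ and bounded by $C\omega a_kh_k\le C\delta a^2$. We fix $\delta$ so small that it is at most half of the above lower bound. The last bracket is bounded by $C_\Lambda a^4\theta$, by \eqref{st} and \eqref{Psi}. Thus, for any $\Lambda$ and all $t_0$ small enough,
\begin{equation}\label{Rb}
c_\Lambda a^2\theta\,\bI\le\fR\le C_\Lambda a^2\theta\,\bI .
\end{equation}

\subsection{Adjusting the energy flux}

Normalize $P$ so that $H'(\vr_\circ)=0$. Consider
\[
D=e-E(\Ov U)=\frac12\sum_k\big(\chi_k'\tr\bA_k-c_k\tr\bS_k\big)-\frac d2\partial_t^2\Psi+H(\vr)-H(\Ov\vr),
\]
which is $C^1$ for $t>0$ as $\beta>\frac12$. Put $g=\partial_tD+\Div(\omega xD)$. We claim that
\begin{equation}\label{g}
|D|\le C_\Lambda a^2\theta,\qquad|g|\le C_\Lambda\omega a^2\theta,\qquad\int g\dd x<0,
\end{equation}
the last for $\Lambda$ large.

The first bound is immediate. For the second, note that $g=\mathcal DD+d\omega D$, where $\mathcal D=\partial_t+\omega x\cdot\Grad$ annihilates functions of $y$. The sum in $D$ is supported in $|y|\le1/\mu$, and its $\mathcal D$-derivative is $O(\omega a^2)$. Further, $\mathcal D\partial_t^2\Psi=4\beta\omega a^4\psi_2$ and
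\[
\mathcal D\big[H(\vr)-H(\Ov\vr)\big]=\omega\big(H'(\vr)-H'(\Ov\vr)\big)x\cdot\Grad\Ov\vr-2\beta\omega a^2fH'(\vr)=O(\omega a^2|f|).
\]
For the third assertion, \eqref{Ak} gives
\[
\int g\dd x=\frac{\rm d}{{\rm d}t}\int D\dd x=-\frac d2\Big(\int\psi\dd y\Big)\frac{{\rm d}^3}{{\rm d}t^3}h^{d+2+2\beta}+\int H'(\vr)\partial_t\vr\dd x .
\]
Here $\partial_t\vr=-\omega a^2(2\beta f-y\cdot\nabla f)$ has $L^1$ norm at most $C\delta h^{d-1+3\beta}$. On its support, $|H'(\vr)|\le C\Lambda^{2\beta}a^2$ by \eqref{st}. With \eqref{psi} we obtain
\[
\int g\dd x\le\big(-c\,\delta^3\Lambda^2+C\delta\Lambda^{2\beta}\big)h^{d-1+5\beta}.
\]
Since $\beta<1$, we can fix $\Lambda$ so that this is negative. Finally we fix $t_0$.

We now use Bogovskii's formula \cite[Section III.3]{Gal}. The field
\[
\vc B(x)=\int g(x')(x-x')\int_1^\infty\phi_h\big(x'+\lambda(x-x')\big)\lambda^{d-1}\dd\lambda\dd x'
\]
is continuous and satisfies $\Div\vc B=g-\phi_h\int g$. For $|x'|\le\Lambda h$ the kernel is bounded by $C_\Lambda|x-x'|^{1-d}$. It vanishes unless $x$ lies on a segment from $x'$ to a point of $B_h$. So for $|x|>h$ only points with $|x'|\ge|x|$ contribute. As $\theta$ is radially non-increasing, \eqref{g} yields $|\vc B|\le C_\Lambda a^3\theta$. Define
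\[
\vF=\cF(\Ov U)-P'(\vr_\circ)\sum_k\chi_k\vm_k+\omega xD-\vc B .
\]
The first two terms are divergence free, whence
\begin{equation}\label{diss}
\partial_te+\Div\vF=\phi_h\int g\dd x\le0 .
\end{equation}
With $\cF_\circ(U)=\cF(U)-P'(\vr_\circ)\vm$, we have
\[
\vQ=\cF_\circ(\Ov U)-\cF_\circ(U)-P'(\vr_\circ)\Grad\partial_t\Psi+\omega xD-\vc B .
\]
For $|y|\le\Lambda$, the derivatives of $\cF_\circ$ in $\vm$ and in $\vr$ between $U$ and $\Ov U$ are $O(a^2)$ and $O(a)$, respectively. Also $|\vm-\Ov\vm|\le C_\Lambda a\theta$ and $|\vr-\Ov\vr|\le C_\Lambda a^2\theta$. Therefore $|\vQ|\le C_\Lambda a^3\theta$.

Together with \eqref{Rb}, this is \eqref{unif} in $\Omega=\{0<t<t_0,\ |x|<\Lambda h(t)\}$. For $|x|\ge\Lambda h(t)$ we have $\fR=0$ and $\vQ=0$. All fields are continuous up to $t=0$, where $\fR=0$ and $U$ equals the new data. Corollary \ref{C1} applies, and Theorem \ref{T1}(i) is proved.

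\section{Global in time solutions}

From now on $p=\vr^\gamma$ and $P=\vr^\gamma/(\gamma-1)$.

\subsection{Regularization of dissipative solutions}

For every $\gamma>1$ and all data of finite energy, a dissipative solution exists, by Breit, Feireisl, and Hofmanov\'a \cite{BFH}. (There $\bM$ and $\fp$ are the moments of a Young measure plus concentration defects.) Two operations preserve this class. First, we may take countable convex combinations of solutions with the same data. Second, we may \emph{restart} at a time $t$, that is, continue with a dissipative solution having data $U(t)$. After the restart, $\cE_{\rm rel}\le\cE(U(t))$.

If $\bS=\bM+\fp\bI$, the first two relations in \eqref{rel} imply $\fR\ge0$ and
\begin{equation}\label{cg}
\frac12\int_{\Td}\tr\fR\le c_\gamma\big(\cE_{\rm rel}-\cE(U)\big),\qquad c_\gamma=\max\Big\{1,\frac{d(\gamma-1)}2\Big\}.
\end{equation}

To regularize in space without changing the data, we average over moving frames.

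\begin{Lemma}\label{L1}
Let $(U,\bM,\fp)$ be a dissipative solution with $\int\vr_0>0$. Let $\sigma\in W^{2,\infty}_{\rm loc}[0,\infty)$, with $\sigma(0)=\sigma'(0)=0$ and $\sigma''\ge0$. Then there is a triple $(U^\sigma,\bM^\sigma,\fp^\sigma)$, equal to the original one as long as $\sigma=0$, that satisfies Definition \ref{D2} except that the energy bound is replaced by
\begin{equation}\label{cost}
\cE^\sigma_{\rm rel}=\cE_{\rm rel}+\frac d2\big((\sigma')^2+\sigma\sigma''\big)\int_{\Td}\vr_0\dd x .
\end{equation}
On any set of times where $1/\sigma$, $\sigma'$ and $\sigma\sigma''$ are bounded, the new fields are bounded in every $C^k(\Td)$ and $\inf\vr^\sigma>0$.
\end{Lemma}

\begin{proof}
For $z\in\R^d$, let $\vr_z,\vm_z,\bM_z,\fp_z$ denote the fields
\[
\vr,\qquad\vm+\sigma'\vr z,\qquad\bM+\sigma'(\vm\otimes z+z\otimes\vm)+(\sigma')^2\vr\,z\otimes z,\qquad\fp,
\]
evaluated at $(t,x-\sigma(t)z)$. They satisfy the first two relations in \eqref{rel}, and
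\[
\partial_t\vr_z+\Div\vm_z=0,\qquad\partial_t\vm_z+\Div(\bM_z+\fp_z\bI)=\sigma''z\vr_z .
\]
Let $\langle\cdot\rangle$ be the average over $z$ for the standard Gaussian measure. Integration by parts in $z$ gives $\langle z\vr_z\rangle=-\sigma\Grad\langle\vr_z\rangle$. So the equations hold for
\[
U^\sigma=\langle U_z\rangle,\qquad\bM^\sigma=\langle\bM_z\rangle+\sigma\sigma''\vr^\sigma\bI,\qquad\fp^\sigma=\langle\fp_z\rangle .
\]
Jensen's inequality preserves the first two relations in \eqref{rel}, and \eqref{cost} follows by integration. The new fields are convolutions of measures of bounded mass with periodized kernels $\sigma^{-d}(\mbox{polynomial}\times\mbox{Gaussian})(x/\sigma)$. For $\sigma$ bounded below, these kernels are bounded in every $C^k(\Td)$, and the periodized Gaussian is bounded away from zero.
\end{proof}

Next we regularize in time and supply the energy flux.

\begin{Lemma}\label{L2}
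Let $J=(t_*,\infty)$. Let $U,\bS\in L^\infty_{\rm loc}(J;C^k(\Td))$ for all $k$ solve \eqref{s1}, with $\vr>0$, $\fR\ge0$ and $\int_{\Td}e\le\cE_*-\kappa(t)$ for a.a.\ $t$. Here $\cE_*$ is a constant and $\kappa$ is positive and continuous. Then there is a smooth subsolution $(U',\bS',\vF')$ in $J\times\Td$ with
\[
\vr'>0,\qquad\fR'\ge\frac{\kappa}{2d}\bI,\qquad\int_{\Td}e'=\cE_*,\qquad\partial_te'+\Div\vF'=0,\qquad\lim_{t\to t_*}\|(U'-U)(t)\|_{L^\infty}=0 .
\]
Suppose in addition that $\kappa$ is constant, that $U,\bS\in L^\infty(J;C^k)$ for all $k$, that $\inf\vr>0$, and that $U$ is smooth with $\fR=0$ on some $[t_*,t_*+\tau]$. Then the new subsolution is bounded, $\inf\vr'>0$, and near $t_*$ we have $U'=U$ and $\fR'=\frac2d(\cE_*-\cE(U(t_*)))\bI$.
\end{Lemma}

\begin{proof}
By \eqref{s1}, $U$ is locally Lipschitz in time with values in every $C^k$. Let $\eta_i$ be a smooth locally finite partition of unity on $J$. Let $\varphi_\epsilon$ be an even mollifier on $\R$, and let $\Gamma_\epsilon$ be the compactly supported solution of $\Gamma_\epsilon''=\varphi_\epsilon-\delta_0$. Then $\|\Gamma_\epsilon\|_{W^{1,1}}=O(\epsilon)$. With convolutions in time, set $\Phi=\sum_i(\eta_i\bS)*\Gamma_{\epsilon_i}$ and
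\[
\vr'=\vr+\Div\Div\Phi,\qquad\vm'=\vm-\Div\partial_t\Phi,\qquad\widehat\bS=\bS+\partial_t^2\Phi=\sum_i(\eta_i\bS)*\varphi_{\epsilon_i}.
\]
These fields solve \eqref{s1}. As $\widehat\bS$ is smooth, so is $U'$. For small $\epsilon_i$, the norm $\|(U'-U)(t)\|_{L^\infty}$ is below any prescribed positive continuous function on $J$.

The lower bound $\cS(U)$ for $\bS$ and the upper bound $\cE_*-\kappa-\int H(\vr)$ for $\frac12\int\tr\bS$ are continuous. So, for small $\epsilon_i$,
\[
\widehat\bS\ge\cS(U')-\frac\kappa{2d}\bI,\qquad\widehat\cE(t):=\int_{\Td}\Big(\frac12\tr\widehat\bS+H(\vr')\Big)\le\cE_*-\frac\kappa2 .
\]
It remains to put $\bS'=\widehat\bS+\frac2d(\cE_*-\widehat\cE(t))\bI$ and $\vF'=-\Grad\Delta_x^{-1}\partial_te'$.

Under the additional hypotheses, we leave $\bS$ unmollified near $t_*$. For large times we take for $\eta_i$ the integer translates of one function, with one common $\epsilon_i$. Then $U'$ and $\bS'$ are bounded together with all their derivatives, and so is $\vF'$.
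\end{proof}

If $c_\gamma>1$, turning the pressure defect $\fp-p(\vr)$ into a stress $\fR$ costs energy. We keep this cost small by restarting finitely many times.

\begin{Lemma}\label{L3}
Let $\gamma>1$ and $\kappa>0$, and let $U_0$ be smooth with $\vr_0>0$. There is a solution $U,\bS\in\bigcap_kL^\infty(0,\infty;C^k)$ of \eqref{s1} with $\inf\vr>0$, $\fR\ge0$ and $\int_{\Td}e\le\cE_0+\kappa$. For small $t$, $U$ is the smooth solution with data $U_0$, and $\fR=0$.
\end{Lemma}

\begin{proof}
Let $\nu=\kappa/(1+2c_\gamma)$. Take the smooth solution on some $[0,2\tau]$ and continue it as a dissipative solution. Apply Lemma \ref{L1} with $\sigma''=\epsilon1_{(\tau,\tau+1)}$, where $\epsilon$ is so small that $\cE^\sigma_{\rm rel}\le\cE_0+\nu$. The resulting fields are bounded in every $C^k$ and have density bounded below on $[0,\infty)$. For $t\le2\tau$ this holds because we average a smooth solution, and for $t\ge2\tau$ it holds by Lemma \ref{L1}. In particular, $\cE(U^\sigma(t))$ is continuous.

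As long as $\cE(U^\sigma(t))\ge\cE_0-\nu$, inequality \eqref{cg} gives $\int e\le\cE_0+\nu+2c_\gamma\nu=\cE_0+\kappa$. If $\cE(U^\sigma(t))$ reaches $\cE_0-\nu$, we stop and repeat the construction from the smooth state reached. Each repetition lowers the energy by $\nu$, so there are at most $\cE_0/\nu$ of them. The last piece extends to $t=\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}(ii)}

We extend the subsolution of Section \ref{S4} in three steps.

\emph{Step 1: smoothing the density at the origin.} Let $r_0=h(t_0/2)/2$. On $[t_0/2,t_0]\times\Ov{B_{r_0}}$, both $\fR>0$ and \eqref{diss} hold strictly and uniformly. Since $\Ov\vr\in C^1$, there is $\Phi_0\in C^2(B_{2r_0})$, smooth off the origin, with $\Delta\Phi_0=\Ov\vr$. Let $\Phi=\xi\,(\phi_\epsilon*\Phi_0-\Phi_0)$, where $\xi\in C_c^\infty(B_{r_0})$ equals $1$ near the origin. Let $\eta(t)$ be smooth, equal to $0$ for $t\le t_0/2$ and to $1$ near $t_0$. We add
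\[
\big(\eta\Delta\Phi,\ -\eta'\Grad\Phi,\ \eta''\Phi\,\bI\big)\quad\mbox{to}\quad(\vr,\vm,\bS)
\]
and keep $\vF$. This preserves \eqref{s1}. As $\Phi\to0$ in $C^2$ for $\epsilon\to0$, the changes in $\fR$, $\vQ$ and $\partial_te$ are uniformly small. For small $\epsilon$ we thus still have a subsolution satisfying \eqref{unif}, and now $U(t_0)$ is smooth on $\Td$.

\emph{Step 2: spreading the stress over the torus.} Choose $t_1>t_0$ such that the smooth solution starting from $U(t_0)$ exists on $[t_0,t_1]$. Let $\lambda(t)$ be affine, with $\lambda(t_0)=r_0$ and $\lambda(t_1)=d$. Put
\[
b=\epsilon\,{\rm e}^{-A(t-t_0)}\sum_{n\in\mathbb Z^d}\phi\Big(\frac{x-n}\lambda\Big),\qquad
\vc J=\epsilon\,{\rm e}^{-A(t-t_0)}\frac{\lambda'}\lambda\sum_{n\in\mathbb Z^d}(x-n)\,\phi\Big(\frac{x-n}\lambda\Big).
\]
Then $|\vc J|\le\lambda'b$ and $\partial_tb+\Div\vc J=(d\lambda'/\lambda-A)b$. On $[t_0,t_1]$, let $U$ be the smooth solution of \eqref{euler} with the force $-\Grad b$, starting from $U(t_0)$. By Proposition \ref{P0}, for any $A$ and all small $\epsilon$ it exists and satisfies $|\Div\vu|\le C$, with $C$ independent of $A$. Setting $\fR=b\bI$ and $\vQ=b\vu+\frac d2\vc J$, we find
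\[
\partial_te+\Div\vF=b\Big(\Div\vu+\frac d2\Big(\frac{d\lambda'}\lambda-A\Big)\Big)\le0
\]
for $A$ large. Condition \eqref{unif} holds in $\{b>0\}$. For small $\epsilon$ we have $b(t_0)\bI\le\fR(t_0-)$, so $e$ does not jump upwards at $t_0$. At time $t_1$ we have $b\ge b_1>0$ on all of $\Td$.

\emph{Step 3: continuation.} Apply Lemma \ref{L3} from the state $U(t_1)$, with $\kappa=\frac d4b_1$. Then apply Lemma \ref{L2} with this $\kappa$ and $\cE_*=\cE(U(t_1))+\frac d2b_1$. We obtain a bounded subsolution on $(t_1,\infty)$, with $\vr$ and $\lambda_{\min}[\fR]$ bounded away from zero. It has $\fR(t_1+)=b_1\bI$, so $e$ does not jump upwards at $t_1$ either.

The three pieces form a subsolution on $(0,\infty)$ that satisfies the hypotheses of Corollary \ref{C1}, with $\Omega=\{\fR>0,\ t\ne t_0,t_1\}$. This completes the proof of Theorem \ref{T1}.

\section{Characterization of wild data}

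We prove Theorem \ref{T2}. Now $c_\gamma=1$ and $H\ge0$. If $\vr_0\equiv0$ there is nothing to prove, so assume $\int\vr_0>0$.

\emph{Proof of (i).} For $t<T_*$ every dissipative solution satisfies $\cE(U(t))=\cE_0$. Since $\cE(U)\le\cE_{\rm rel}\le\cE_0$, the first two relations in \eqref{rel} are equalities for a.a.\ $t<T_*$. Suppose that two dissipative solutions differ at some $t<T_*$. Their mean is a dissipative solution, and its energy at time $t$ is less than $\cE_0$. Indeed, $P$ is strictly convex, and $|\vm|^2/\vr$ is convex, and strictly convex in $\vm$ for fixed $\vr>0$. This contradicts the definition of $T_*$. In particular, if $T_*=\infty$ we have a global weak solution.

\emph{Proof of (ii).} For each $j\ge1$ there are a time $t_j\in[T_*,T_*+1/j)$ and a dissipative solution $U_j$ with $\cE(U_j(t_j))=\cE_0-\delta_j$, $\delta_j>0$. Restart $U_j$ at $t_j$ and form $U=\sum_j2^{-j}U_j$. This dissipative solution satisfies
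\[
\cE_{\rm rel}(t)\le\cE_0-\kappa_0(t),\qquad\kappa_0(t)=\sum_{j:\,t_j<t}2^{-j}\delta_j .
\]
The function $\kappa_0\le\cE_0$ is non-decreasing, vanishes on $[0,T_*]$, and is positive for $t>T_*$.

Apply Lemma \ref{L1} with $\sigma''=\epsilon\kappa_01_{\{t<T_*+1\}}$. Then $\sigma>0$ exactly for $t>T_*$, and $(\sigma')^2+\sigma\sigma''\le2\epsilon^2\kappa_0^2$. For small $\epsilon$, \eqref{cost} and \eqref{cg} show that $U^\sigma$ and $\bS=\bM^\sigma+\fp^\sigma\bI$ satisfy
\[
\int_{\Td}e\le\cE^\sigma_{\rm rel}\le\cE_0-\tfrac12\kappa_0 .
\]
Apply Lemma \ref{L2} on $J=(T_*,\infty)$, with $\cE_*=\cE_0$ and a positive continuous $\kappa\le\kappa_0/2$. We obtain a smooth subsolution $(U',\bS',\vF')$ with $\fR'>0$ and equality in \eqref{s2}. The field $\bS'\ge0$ is bounded in $L^\infty(J;L^1)$, and $U'(t)\rightharpoonup U(T_*)$ as $t\to T_*$. So, extended by $(U,\cS(U))$ for $t<T_*$, the pair $(U',\bS')$ solves \eqref{s1} on $(0,\infty)$ with data $U_0$.

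Now apply Proposition \ref{P1} in $\Omega=J\times\Td$, and put $U^\alpha=(\vr',\vm^\alpha)$ for $t>T_*$ and $U^\alpha=U$ for $t\le T_*$. The cubes are locally finite in $\Omega$, so the local energy equality holds there. On each cube, the third equation in \eqref{lin} gives $\int_{\Td}\tr w_2\dd x=0$ for a.a.\ $t$. Hence $\cE(U^\alpha(t))=\cE_0$ for a.a.\ $t$.

Consequently, the sums of $w_1$ and of $w_2$ over all cubes converge in $L^1_{\rm loc}(\R\times\Td)$, and they solve the first two equations in \eqref{lin} on $\R\times\Td$. Thus $U^\alpha$ satisfies \eqref{w1}, \eqref{w2}, and its weakly continuous representative is a finite energy weak solution. Every strip $T_*<t<T_*+\tau$ contains a cube, so the $U^\alpha$ are pairwise distinct there.

\emph{Proof of (iii).} We have $\cE(U^\alpha(t))\le\cE_0$ for all $t$, and $U^\alpha(t)\rightharpoonup U_0$ as $t\to0$. The kinetic and the potential energy are both weakly lower semicontinuous, so each converges to its initial value. By uniform convexity, $\vr'(t)\to\vr_0$ in $L^\gamma$. Any weak $L^2$ limit point of $\vm^\alpha/\sqrt{\vr'}$ then equals $\vm_0/\sqrt{\vr_0}$ on $\{\vr_0>0\}$. Convergence of the norms implies $\vm^\alpha/\sqrt{\vr'}\to\vm_0/\sqrt{\vr_0}$ in $L^2$, and (iii) follows. \qed

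\section{Concluding remarks}

One would like every finite energy datum to have a solution satisfying \eqref{w3} with a locally integrable flux. This is false, so the local energy balance in Theorem \ref{T2}(ii) cannot be extended to $(0,T_*)$ in general.

\begin{Proposition}
For any $\gamma>1$ there is $f\in L^2(\mathbb T^1)\setminus L^3(\mathbb T^1)$ such that the steady shear flow $\vr=1$, $\vu=f(x_2)\vc e_1$ is the only dissipative solution with its initial data. Its energy flux is not integrable on any strip $(t_1,t_2)\times\Td$.
\end{Proposition}

\begin{proof}
Choose inductively smooth $f_j\ge0$ with $\|f_j\|_{L^3}\ge j$ and $\|f_j\|_{L^2}\le2^{-j}\exp(-i\|g_i'\|_{L^\infty})$ for all $i<j$, where $g_i=f_1+\dots+f_i$. Let $f=\sum f_j$. Given a dissipative solution, put $\vv=g_i(x_2)\vc e_1$ and
\[
Y_i(t)=\cE_0-P(1)+\int_{\Td}\big(\tfrac12\vr|\vv|^2-\vm\cdot\vv\big)\dd x,\qquad
\mathbb N=\bM-\vm\otimes\vv-\vv\otimes\vm+\vr\,\vv\otimes\vv .
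\]
By \eqref{rel}, $\mathbb N\ge\vr(\vu-\vv)\otimes(\vu-\vv)$ and $Y_i\ge\frac12\int\tr\mathbb N+\int(P(\vr)-P(1))$. The last integral is non-negative by Jensen's inequality. The equations give $Y_i'=-\int g_i'\,\mathbb N_{12}\le\|g_i'\|_{L^\infty}Y_i$. Hence
\[
Y_i(t)\le\tfrac12\|f-g_i\|_{L^2}^2\exp\big(t\|g_i'\|_{L^\infty}\big)\to0\quad\mbox{as } i\to\infty .
\]
It follows that $\vr=1$ and $\vu=f(x_2)\vc e_1$.
\end{proof}

Several questions remain open. Theorem \ref{T1} does not cover the endpoint $s=1+d/q$, and we have shown its range to be optimal only for $q=2$. In Theorem \ref{T2} we claim neither boundedness as $t\to T_*$ nor, if $T_*>0$, the local energy inequality up to and across $T_*$, even for bounded data. Finally, the proof of Theorem \ref{T2} needs $c_\gamma=1$. For $\gamma>1+2/d$ the restarting argument of Lemma \ref{L3} requires a fixed positive energy gap, which is not available as $t\to T_*$, and we do not know whether the theorem holds in that range.

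\begin{thebibliography}{99}

\bibitem{BM} D.~W. Boutros and S. Markfelder. Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data. arXiv:2606.14308, 2026.

\bibitem{BFH} D. Breit, E. Feireisl, and M. Hofmanov\'a. Solution semiflow to the isentropic Euler system. \emph{Arch. Ration. Mech. Anal.} 235:167--194, 2020.

\bibitem{CVY} R.~M. Chen, A.~F. Vasseur, and C. Yu. Global ill-posedness for a dense set of initial data to the isentropic system of gas dynamics. \emph{Adv. Math.} 393, 2021.

\bibitem{CZZ} A. Cheskidov, Z. Zeng, and D. Zhang. Admissible solutions of the Euler equations. arXiv:2610.22491, 2026.

\bibitem{CF} E. Chiodaroli and E. Feireisl. On the density of ``wild'' initial data for the barotropic Euler system. arXiv:2208.04810, 2022.

\bibitem{CKMS} E. Chiodaroli, O. Kreml, V. M\'acha, and S. Schwarzacher. Non-uniqueness of admissible weak solutions to the compressible Euler equations with smooth initial data. arXiv:1812.09917, 2018.

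\bibitem{Daf} C.~M. Dafermos. \emph{Hyperbolic conservation laws in continuum physics}. 4th ed., Springer, 2016.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195:225--260, 2010.

\bibitem{DW} J. Demmel and E. Wiedemann. Global existence of admissible weak solutions for the incompressible Euler equations. arXiv:2612.15427, 2026.

\bibitem{FF} F. Fanelli and E. Feireisl. Some remarks on steady solutions to the Euler system in $\R^d$. arXiv:2012.05994, 2020.

\bibitem{Gal} G.~P. Galdi. \emph{An introduction to the mathematical theory of the Navier--Stokes equations}. 2nd ed., Springer, 2011.

\bibitem{Gav} A.~V. Gavrilov. A steady Euler flow with compact support. \emph{Geom. Funct. Anal.} 29:190--197, 2019.

\bibitem{GK} B. Gebhard and J.~J. Kolumb\'an. On bounded two-dimensional globally dissipative Euler flows. \emph{SIAM J. Math. Anal.} 54, 2022.

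\bibitem{Kato} T. Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Ration. Mech. Anal.} 58:181--205, 1975.

\bibitem{Mar} S. Markfelder. A new convex integration approach for the compressible Euler equations and failure of the local maximal dissipation criterion. \emph{Nonlinearity} 37:115022, 2024.

\bibitem{Men} F. Mengual. Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vorticity data. \emph{Comm. Math. Phys.} 405, 2024.

\bibitem{SW} L. Sz\'ekelyhidi, Jr. and E. Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.} 206:333--366, 2012.

\end{thebibliography}

\end{document}
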